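# THE RANDOMLY UNCONDITIONAL BASIC SEQUENCE PROBLEM

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Banach space such that no basic sequence in any of its quotients satisfies either half of the condition for unconditionality: the norm of a sum neither controls, nor is controlled by, its average over random signs. The space is a weak Hilbert space with constants as close to 1 as we wish, and every operator from a subspace to a quotient is scalar plus compact.

## §0. Introduction.

Let $(z_n)$ be a basic sequence, let $(\xi_n)$ be independent random signs, and write $\|x\|_2=(\mathbb E\|x\|^2)^{1/2}$ for a random vector $x$. Then $(z_n)$ is unconditional if and only if, for some $C$ and all finitely supported $(a_n)$, both of the following hold:

$$\Big\|\sum a_n\xi_nz_n\Big\|_2\le C\Big\|\sum a_nz_n\Big\|,\qquad \Big\|\sum a_nz_n\Big\|\le C\Big\|\sum a_n\xi_nz_n\Big\|_2 .$$

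A sequence satisfying the first inequality is called *RUC*, for random unconditional convergence [BKPS]. One satisfying the second is called *RUD*, for random unconditional divergence [LT]. Each property is strictly weaker than unconditionality, even in Hilbert space.

Gowers and Maurey [GM] constructed a reflexive space with no unconditional basic sequence. It is hereditarily indecomposable (H.I.), and in the complex case its operators are scalar plus strictly singular. Ferenczi found a uniformly convex H.I. space [F1] and a space all of whose infinite-dimensional quotients are H.I. [F2]. Argyros and Haydon [AH] found an H.I. space whose operators are scalar plus compact. Recently Wang and Zhu [WZ] constructed a real reflexive space in which every operator from a subspace into the space is scalar plus compact.

These results leave open whether every Banach space contains a basic sequence with at least one of the two random properties. We show that the answer is no, even for spaces extremely close to Hilbert space.

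**Theorem 0·1.** *Let $\epsilon>0$ and let $\Delta:\mathbb N\to\mathbb N$ be any function. There is a reflexive Banach space $X$, real or complex, with a bimonotone basis $(e_n)$ and the following properties.*

*(i) No quotient of $X$, including $X$ itself, contains an infinite RUC or RUD basic sequence. More generally, if $(z_n)$ is a basic sequence in a quotient of $X$ and $(\xi_n)$ is any uniformly bounded orthonormal sequence of random variables, then both inequalities above fail for every $C$.*

*(ii) If $Y,Z$ are closed subspaces of $X$ and $Q:X\to X/Z$ is the quotient map, then every bounded operator from $Y$ to $X/Z$ is a compact perturbation of a multiple of $Q|_Y$.*

*(iii) For every $p$, every subspace of $X_p=[e_n:n\ge p]$ of dimension at most $\Delta(p)$ is $(1+\epsilon)$-isomorphic to a Hilbert space and $(1+\epsilon)$-complemented in $X$.*

Take $\Delta(p)\ge2p$ and intersect an $n$-dimensional subspace with $X_{\lceil n/2\rceil}$. This shows that $X$ is a weak Hilbert space in the sense of Pisier [P2]. By (ii), every infinite-dimensional quotient of a subspace of $X$ is H.I. and has only scalar-plus-compact operators. In particular $X$ is an H.I. weak Hilbert space, as asked for by Casazza (see [ABR, Problem 2]).

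Part (iii) is sharp in two respects. The number $\epsilon$ cannot be made to tend to zero with $p$, and no space satisfying (i) has the UMD property. We have not determined whether such a space can have type 2 or cotype 2.

The square of our norm is a sum $\sum_k\phi_k$, where $\phi_k$ is defined from the $\phi_l$ with $l>k$. For even $k$ it measures how much of the sequence $(\phi_l(x))$ is spread out at a prescribed complexity. For odd $k$ it measures the distance of $x$ from a coded sequence of finite-dimensional subspaces. Each operation gains only a bounded factor, and the large ratios come from iteration.

Several ingredients are borrowed. The coding comes from [MR] and [GM], and separating $Tx$ from the line through $x$ comes from [AH]. Summing squares of seminorms, and treating those seminorms as further coordinates, appears in [WZ]. Families closed under non-successive unions, and the derivation of (iii) by a norming-set argument, go back to Johnson's work on modified Tsirelson spaces [J]. Our weights are repeated averages as in [AMT], and Lemma 2 is an argument of Kalton [K].

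The first section contains two preliminary lemmas. The second defines $X$ and proves (iii), and the third gives three estimates for the norm. The fourth proves (i). The last proves (ii) and the two sharpness statements.

## §1. Weights and convexity.

Intervals of $\mathbb N$ may be empty or infinite, and we identify an interval with the corresponding projection on $c_{00}$. An interval $E$ *splits* a set if it contains some but not all of its elements. The $k$th coordinate of $x$ is $x(k)$.

Fix a non-decreasing function $h:\mathbb N\to\mathbb N$ with $h(p)>p$. Let $\mathcal S_d=\{\emptyset\}$ for $d<0$, and let $\mathcal S_0$ consist of the sets with at most one element. For $d\ge0$, let $\mathcal S_{d+1}$ consist of $\emptyset$ and the sets $F$ that are unions of at most $5h(\min F)$ members of $\mathcal S_d$.

These families increase with $d$ and are closed under taking subsets. Every finite set belongs to one of them. The following facts are immediate by induction.

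(S1) A union of at most $5h(p)$ members of $\mathcal S_d$, all contained in $[p,\infty)$, belongs to $\mathcal S_{d+1}$.

(S2) If $F\in\mathcal S_d$, then $\{\max(q,p):q\in F\}\in\mathcal S_d$. We call this *moving $F$ into* $[p,\infty)$.

Given $p_0<p_1<\cdots$, we call the intervals $I_i=(p_{i-1},p_i]$ *windows*. A *weight of order* 0 is a point mass on the set of indices $i$. A *weight of order $d+1$* is an average of $m$ weights of order $d$ with successive supports, where $m\le h(\min I_i)$ for every index $i$ that occurs. For a weight $\mu$ put

$$\mu[F]=\sum\{\mu_i:I_i\cap F\ne\emptyset\}.$$

By (S1) we also have the following.

(S3) If $\mu$ has order $d$, $a\ge0$, and $F_i\subset I_i$ belong to $\mathcal S_a$, then $\bigcup_{\mu_i>0}F_i\in\mathcal S_{a+d}$.

**Lemma 1.** *For $d\ge0$ and $c>0$ there are weights $\mu$ of order $d+1$, supported arbitrarily far out, with $\mu[F]\le c$ for every $F\in\mathcal S_d$.*

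**Proof.** Take $m\ge2/c$ and use only windows on which $h\ge m$. If $d=0$, average $m$ point masses.

If $d>0$, choose successive weights $\mu^1,\dots,\mu^m$ of order $d$ by induction. Writing $q_l$ for the last point of the last window of $\mu^l$, arrange that $\mu^l[G]\le c/(10h(q_{l-1}))$ for $l>1$ and $G\in\mathcal S_{d-1}$. Let $\mu$ be their average.

Let $F\in\mathcal S_d$, and let $l_0$ be least such that $F$ meets a window of $\mu^{l_0}$. Then $F$ is a union of at most $5h(q_{l_0})$ members of $\mathcal S_{d-1}$, so $\mu^l[F]\le c/2$ for $l>l_0$. Hence $\mu[F]\le1/m+c/2\le c$. ∎

Let $\psi:c_{00}\to[0,\infty)$ satisfy $\psi(\lambda x)=|\lambda|^2\psi(x)$. Write $\widehat\psi$ for the square of the Minkowski functional of the convex hull of $\{\psi\le1\}$. A *contraction* will mean a scalar matrix of norm at most 1 on Euclidean space.

**Lemma 2.** *Any inequality $\sum_i\psi(\sum_lU_{il}x_l)\le\Lambda\sum_l\psi(x_l)$, with $U_{il}$ linear and valid for all $x_l$, also holds for $\widehat\psi$. If it holds with $\Lambda=1.1$ for all $2\times2$ contractions, then $\psi/100\le\widehat\psi\le\psi$.*

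**Proof.** Write $x_l$ as the mean of a finitely valued random vector on which $\psi\le\widehat\psi(x_l)+c$, with $c>0$ arbitrary. Jensen's inequality gives the first assertion.

For the second, put $q=\psi^{1/2}$ and $B=\{q\le1\}$. The hypothesis gives

$$q(x+y)\le\Lambda^{1/2}(q(x)+q(y)),\qquad \min_\pm\psi(x\pm y)\le\Lambda(\psi(x)+\psi(y)).$$

Thus any $2^k$ elements $x_i$ of $B$ have a signed sum with $q\le(2\Lambda)^{k/2}$, and we may assume that at most half the signs are positive. Since

$$\sum x_i=2\sum_{\text{positive}}x_i-\sum\pm x_i,$$

their average is an average of $2^{k-1}$ elements of $B$ (some possibly zero) plus a vector $w_k$ with $q(w_k)\le(\Lambda/2)^{k/2}$. Repeating this, the average is $w_0+\dots+w_k$, and on it

$$q\le\sum_{i\ge0}\Lambda^{(i+1)/2}(\Lambda/2)^{i/2}<5 .$$

Every convex combination of elements of $B$ is twice such an average, as one sees by rounding its coefficients down to dyadic rationals. Hence $q\le10$ on the convex hull of $B$. ∎

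## §2. The space.

Fix $0<s\le1/11$, and put $\Theta=10^8$ and $c_k=2^{-k}10^{-11}$. Starting from $D_0=\tau_0=0$, define

$$s_k=\frac{2^{-k}s}{D_{k-1}+1},\qquad b_k=D_{k-1}+\tau_k+k,\qquad D_k=b_k+\tau_k+k,$$

where $\tau_k\ge\tau_{k-1}$ is an integer with $e^{-s_k\tau_k}\le c_k$. Put $a_k=b_{k+2}+k+2$ and $\Lambda_k=\exp\sum_{l\ge k}s_l$. Then

$$\Lambda_1\le e^s\le1.1,\qquad \Lambda_{k+1}^{D_k+1}\le2,\qquad \sum_k(\Lambda_k-1)<\infty, \tag{1}$$

$$a_k+\tau_k\le D_{k+2},\qquad a_k\ge D_k+k+1,\qquad b_k-\tau_k>D_{k-1}. \tag{2}$$

The numbers $\pi_k(m)=(1-e^{-s_k})e^{-s_km}$, $m\ge0$, have sum 1. They satisfy $\pi_k(m)=e^{s_k}\pi_k(m+1)$ and $\sum_{m>\tau_k}\pi_k(m)\le c_k$.

We next describe the coding. A *label* is a pair $(J,W)$, where $J$ is a non-empty finite interval and $W$ is a subspace of $Jc_{00}$ spanned by vectors with coordinates in $\mathbb Q$ or $\mathbb Q(i)$. A *chain* is an infinite sequence of labels $(J_t,W_t)$ with $J_1<J_2<\cdots$.

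Fix an injection $\sigma$ which assigns a multiple of 4 to each odd $r$ together with a finite, possibly empty, sequence of labels. We require its value to exceed $r+1$ and every point of the intervals of those labels. Let $T_r$ be the set of values of $\sigma$ with first argument $r$. The sets $T_r$ are disjoint.

A family $L=(L_k)_{k\in T_r}$ of linear subspaces of $c_{00}$ is *$d$-admissible* if, for every chain,

$$\{\max J_t:W_t\not\subset L_{k_t}\}\in\mathcal S_d,\qquad\text{where } k_t=\sigma\big(r,(J_1,W_1),\dots,(J_{t-1},W_{t-1})\big).$$

A *system* is a sequence $\Phi=(\phi_k)$ of squares of seminorms on $c_{00}$ with the following two properties.

(A) $\phi_k(Ex)\le\phi_k(x)$ for every interval $E$, and $\phi_k(x)=0$ if $x$ is supported in $[1,k)$.

(B) Let $n\le h(p)$, let $E_1,\dots,E_n$ be disjoint intervals in $[p,\infty)$, and let $U_{il}=\sum_ma^m_{il}E_m$, where each $(a^m_{il})_{i,l}$ is an $n\times n$ contraction. Then for all $x_1,\dots,x_n$,

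$$\sum_i\phi_k\Big(\sum_lU_{il}x_l\Big)\le\Lambda_k\sum_l\phi_k(x_l).$$

For a finite set $F$, put $k^F=\min\{q\in F:q\ge k\}$, with $\min\emptyset=\infty$. Given a system and an even $j$, define

$$B_j(x;F,G)=\sum_{k>j}\phi_k\big([k^F,k^G)x\big),\qquad \beta^j_{a,b}(x)=\max_{F\in\mathcal S_a}\min_{G\in\mathcal S_b}B_j(x;F,G),$$

$$\psi_j(x)=\sum_{m\ge0}\pi_j(m)\,\beta^j_{a_j+m,\,b_j-m}(x).$$

For each $x$, the function $B_j$ takes finitely many values. It increases with $F$ and decreases with $G$. For odd $r$ and $d\ge0$, define

$$\gamma^r_d(x)=\sup_{L,E}\sum_{k\in T_r}\inf_{z\in L_k}\phi_k(Ex-z),$$

where $L$ is $d$-admissible and $E$ is an interval.

**Lemma 3.** *There is a system such that, for even $j$ and odd $r$,*

$$\phi_j(x)=|x(j)|^2+200\,\widehat\psi_j(x),\qquad \phi_r(x)=|x(r)|^2+\Theta\sum_{m\ge0}\pi_r(m)\gamma^r_m(x).$$

*Moreover $\psi_j\le100\,\widehat\psi_j$.*

**Proof.** Given a system $\Phi$, let $\Phi'$ be defined by the right-hand sides. We first show that $\Phi'$ is a system. Its terms are squares of seminorms, property (A) is clear, and the coordinate terms satisfy (B). Put $y_i=\sum_lU_{il}x_l$. By (A) we may assume that the $x_l$ are supported in $[p,\infty)$.

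Let $j$ be even, and choose $F_i\in\mathcal S_a$ attaining $\beta^j_{a,b}(y_i)$. Moving $F_i$ into $[p,\infty)$ does not decrease $B_j(y_i;F_i,G)$ for any $G$. So we may assume that $F=\bigcup F_i\in\mathcal S_{a+1}$. Choose $G_l\in\mathcal S_{b-1}$ minimizing $B_j(x_l;F,\cdot)$. These too may be moved into $[p,\infty)$, so that $G=\bigcup G_l\in\mathcal S_b$. Since the $U_{il}$ commute with interval projections,

$$\sum_i\beta^j_{a,b}(y_i)\le\sum_iB_j(y_i;F,G)\le\Lambda_{j+1}\sum_lB_j(x_l;F,G)\le\Lambda_{j+1}\sum_l\beta^j_{a+1,b-1}(x_l).$$

Summing against $\pi_j$ gives (B) for $\psi_j$, with constant $e^{s_j}\Lambda_{j+1}=\Lambda_j$. Lemma 2 gives (B) for $\widehat\psi_j$, and also $\psi_j\le100\widehat\psi_j$.

Let $r$ be odd, and take $d$-admissible families $L^i$ and intervals $E^i$ for $i\le n$. Put

$$L_k=\{z:E^iU_{il}z\in L^i_k\text{ for all }i,l\}.$$

Consider a chain. We have $W_t\subset L_{k_t}$ if $\max J_t<p$. We also have this if $W_t\subset L^i_{k_t}$ for every $i$ and none of the $2n$ intervals $E_m,E^i$ splits $J_t$. Each interval splits at most two of the $J_t$, so $L$ is $(d+1)$-admissible by (S1). For $z_1,\dots,z_n\in L_k$,

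$$\sum_i\inf_{z\in L_k^i}\phi_k(E^iy_i-z)\le\sum_i\phi_k\Big(\sum_lU_{il}(x_l-z_l)\Big)\le\Lambda_{r+1}\sum_l\phi_k(x_l-z_l).$$

Hence $\sum_i\gamma^r_d(y_i)\le\Lambda_{r+1}\sum_l\gamma^r_{d+1}(x_l)$. Summing against $\pi_r$ gives (B).

The map $\Phi\mapsto\Phi'$ preserves the pointwise order. Consider the systems with $\Phi\le\Phi'$, which include the zero system. They satisfy $\phi_k(x)\le|x(k)|^2+\Theta\sum_{l>k}\phi_l(x)$, so by (A) and downward induction they are uniformly bounded at each $x$. The supremum of a totally ordered family of them is therefore another one. By Zorn's lemma there is a maximal one, and it satisfies $\Phi=\Phi'$. ∎

Fix such a system. Write $N_I=\sum_{k\in I}\phi_k$ and $N=N_{\mathbb N}$, and use $N_{>K}$ and $N_{\ge K}$ in the obvious sense. Let $X$ be the completion of $c_{00}$ in the norm $\|x\|=N(x)^{1/2}$. By (A), the unit vectors form a bimonotone basis.

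For even $j$ we always have $\phi_j\ge2\beta^j_{a_j,b_j}$. If $x(j)=0$, then

$$\phi_j(x)\le200N_{>j}(x),\qquad \phi_j(x)\le200\big(c_jN(x)+\beta^j_{a_j+\tau_j,\,b_j-\tau_j}(x)\big). \tag{3}$$

For odd $r$, if $x(r)=0$, then

$$\phi_r(x)\le\Theta N_{T_r}(x),\qquad \phi_r(x)\le\Theta\big(c_rN(x)+\gamma^r_{\tau_r}(x)\big). \tag{4}$$

If $E_1,\dots,E_n$ are disjoint intervals in $[p,\infty)$ and $n\le h(p)$, then two special cases of (B) are

$$\phi_k\Big(\sum_iE_ix_i\Big)\le\Lambda_k\sum_i\phi_k(x_i),\qquad \sum_i\phi_k(E_ix)\le\Lambda_k\phi_k(x). \tag{5}$$

Summed over $k$, the first shows that the basis is shrinking, and the second that it is boundedly complete. Thus $X$ is reflexive.

**Proof of Theorem 0·1(iii).** We now specify $s$ and $h$. Take $s$ so small that $e^{s/2}(1+\epsilon/3)\le1+\epsilon$. Choose $R(p)$ so that every normed space of dimension at most $\Delta(p)$ is $(1+\epsilon/3)$-normed by $R(p)$ functionals of norm 1, and take $h(p)>R(p)^2$.

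By (B), for $n\le h(p)$ and every $n\times n$ contraction, the inequality

$$\sum_i\Big\|\sum_la_{il}x_l\Big\|^2\le e^s\sum_l\|x_l\|^2$$

holds in $X_p$, and hence in its quotients. By the Lindenstrauss–Pełczyński–Kwapień criterion [P1, Chapter 2], a space in which it holds for all $n$ is $e^{s/2}$-isomorphic to a Hilbert space.

In a space of dimension at most $R$ it is enough to check $n=R^2+1$. Indeed, $(y_i)$ is the image of $(x_l)$ under a contraction exactly when $\sum|f(y_i)|^2\le\sum|f(x_l)|^2$ for every functional $f$. By Carathéodory's theorem, either family can be replaced by $R^2+1$ vectors without changing its quadratic form or the sum of the squares of its norms.

Now let $V\subset X_p$ have dimension at most $\Delta(p)$. Extend $R(p)$ norming functionals for $V$ to $X_p$, and factor out their common kernel. The quotient is $e^{s/2}$-isomorphic to a Hilbert space, and the quotient map is a $(1+\epsilon/3)$-embedding on $V$. This gives the required isomorphism. Pulling back the orthogonal projection gives the required projection, since $X_p$ is 1-complemented in $X$. ∎

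## §3. Three estimates.

The first estimate says that a vector supported far out has a fixed proportion of its norm in seminorms of large index. Put $C_0=10^{12}$.

**Lemma 4.** *If $x\in c_{00}$ is supported in $(K,\infty)$, then $N(x)\le C_0N_{>K}(x)$.*

**Proof.** For even $j\le K$ choose $F_j\subset[K,\infty)$ attaining $\beta_j=\beta^j_{a_j+\tau_j,b_j-\tau_j}(x)$. Put

$$G_j=\{K\}\cup\bigcup\{F_i:i\text{ even},\ i\le j-4\}.$$

By (2) and (S1), $G_j\in\mathcal S_{D_{j-2}+1}\subset\mathcal S_{b_j-\tau_j}$. Since $K\in G_j$, the terms $k\le K$ of $B_j(x;F_j,G_j)$ vanish. Thus

$$\beta_j\le\sum_{k>K}\phi_k\big([k^{F_j},k^{G_j})x\big).$$

For fixed $k$, these intervals are disjoint as $j$ runs through a residue class modulo 4. So (5) gives $\sum_j\beta_j\le4N_{>K}(x)$.

Let $S$ be the sum of $\phi_j(x)$ over even $j\le K$. By (3), $S\le200\cdot10^{-11}N(x)+800N_{>K}(x)$. By (4) and the disjointness of the $T_r$, we have $N(x)\le(1+\Theta)(S+N_{>K}(x))$. Substituting and rearranging gives the result. ∎

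Put

$$N^F_{>K}(x)=\sum_{k>K}\phi_k\big([k^F,\infty)x\big).$$

We think of this as the part of $N_{>K}(x)$ captured by $F$. The next lemma will show that a set of bounded complexity captures about half of it.

**Lemma 5.** *Let $l$ be even and put $\kappa_l=\sum_{k>l}(\Lambda_k-1)$. For every $x\in c_{00}$ there is $F\in\mathcal S_{b_l+l}$ such that, for all $K$,*

$$N_{\ge l}(x)\ge2\big(\Lambda_{K+1}^{-1}N_{>K}(x)-N^F_{>K}(x)-\kappa_lN(x)\big).$$

**Proof.** Put $\nu_d=\min_{F\in\mathcal S_d}\sum_k\phi_k([1,k^F)x)$. Then $\nu_d\le N(x)$, and $\nu_d=0$ for large $d$.

Let $j$ be even, let $F$ attain $\nu_{a_j}$, and let $G\in\mathcal S_{b_j}$. The set $G\cup[1,j]$ belongs to $\mathcal S_{b_j+j}$. Using it to estimate $\nu_{b_j+j}$, and applying (5) with two intervals, we get

$$\nu_{b_j+j}\le\sum_{k>j}\phi_k([1,k^G)x)\le\Lambda_{j+1}\big(\nu_{a_j}+B_j(x;F,G)\big).$$

Minimizing over $G$ gives

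$$\tfrac12\phi_j(x)\ge\nu_{b_j+j}-\nu_{a_j}-(\Lambda_{j+1}-1)N(x).$$

Since $a_j=b_{j+2}+j+2$, the sum over even $j\ge l$ telescopes, and $N_{\ge l}(x)\ge2(\nu_{b_l+l}-\kappa_lN(x))$. Finally, if $F$ attains $\nu_{b_l+l}$, then (5) gives $N_{>K}(x)\le\Lambda_{K+1}(\nu_{b_l+l}+N^F_{>K}(x))$. ∎

From now on, random vectors, functionals and sets are finitely valued measurable functions on a fixed probability space. The vectors and functionals have finite support. An inequality without an expectation is meant to hold at every point.

**Lemma 6.** *Let $x_i$ be random vectors supported in windows $I_i=(p_{i-1},p_i]$, with $\|x_i\|^2\le H$. Suppose that $\mathbb E\phi_k(x_i)\le\rho_k$ for $k\le p_{i-1}$, where $\sum\rho_k<\infty$. For every even $j$ there is a weight $\mu$ of order $D_j+1$, with windows in $(j,\infty)$, such that $\mu[F]\le c_j$ for $F\in\mathcal S_{D_j}$ and the following hold for $y=\sum\mu_i^{1/2}x_i$.*

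*(a) $\phi_k(\sum\mu_i^{1/2}z_i)\le2\sum\mu_i\phi_k(z_i)$ whenever $k>j$ and each $z_i$ is supported in $I_i$.*

*(b) $\|y\|^2\le2C_0H$.*

*(c) $\mathbb E\phi_k(y)\le Cc_k$ for even $k<j$, where $C$ depends only on $H$.*

**Proof.** Choose $q\ge j$ with $\sum_{k>q}\rho_k\le c_j$, and take $\mu$ from Lemma 1 with windows beyond $q$. Applying (5) a total of $D_j+1$ times and using (1) gives (a). Then (b) follows from Lemma 4.

For (c), use (3) and (2), taking $G=\{q\}$. This gives

$$\phi_k(y)\le200\Big(c_kN(y)+\max_{F\in\mathcal S_{D_j}}N^F_{>q}(y)\Big).$$

If $F$ misses $I_i$, then $\phi_l([l^F,\infty)x_i)=0$ for all $l>p_{i-1}$. So by (a), the maximum is at most

$$2c_jH+2\sum_i\mu_iN_{(q,p_{i-1}]}(x_i).$$

The expectation of this is at most $2c_j(H+1)$, and $c_j\le c_k$. ∎

## §4. The failure of random unconditionality.

A *pair* $(x,f)$ consists of successive finite intervals $E_n$, together with random vectors $x_n$ and random functionals $f_n$ supported in $E_n$, such that:

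- $\|x_n\|^2\le H$ and $\|f_n\|^2\le H$ for some $H$;
- either all the $x_n$ or all the $f_n$ are non-random;
- $f_n(x_n)\to0$ weakly in $L_2$.

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Given a pair, let $\mathcal W$ be the space of sequences $v=(v_n)$ of random vectors, with $v_n$ supported in $E_n$ and $\sup\|v_n\|_2<\infty$. Put

$$M(v)=\lim_{K\to\infty}\lim_{\mathcal U}\mathbb EN_{>K}(v_n),\qquad f(v)=\lim_{\mathcal U}\mathbb Ef_n(v_n),\qquad |f|=\sup\{|f(v)|:M(v)\le1\}.$$

By Lemma 4,

$$M(v)\le\lim_{\mathcal U}\|v_n\|_2^2\le C_0M(v),\qquad \lim_{\mathcal U}\|f_n\|_2\le|f|<\infty. \tag{6}$$

The *size* of the pair is $M(x)^{1/2}|f|$. A *blocking* of it is a pair of the form $u_l=\sum_n\lambda^l_nx_n$, $g_l=\sum_n\lambda_n^lf_n$, where the $\lambda^l$ are successive, finitely supported, non-negative unit vectors of $\ell_2$. Our aim is to find blockings of arbitrarily small size.

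**Lemma 7.** *Let $|f|\le1$ and $\eta>0$. There are an integer $a\ge0$ and random sets $F_n\in\mathcal S_a$ with the following property. For each $K$ and $\mathcal U$-almost all $n$, every random vector $w$ supported in $E_n$ satisfies*

$$|\mathbb Ef_n(w)|\le\big(2\,\mathbb EN^{F_n}_{>K}(w)\big)^{1/2}+\tfrac\eta2\big(\mathbb EN_{>K}(w)\big)^{1/2}.$$

**Proof.** For a sequence $F=(F_n)$ of random sets, all lying in one family $\mathcal S_a$, put

$$M_F(v)=\lim_K\lim_{\mathcal U}\mathbb EN^{F_n}_{>K}(v_n).$$

This is the square of a seminorm. By (B) and the fact that $\Lambda_K\to1$, it satisfies the parallelogram inequality, and hence the parallelogram identity. So it is a positive semidefinite Hermitian form.

These forms are directed upwards, since we may take unions of the sets. Their supremum $M_0$ is therefore also such a form, and $M_0\le M$. In Lemma 5, take expectations and then limits in $n$, $K$ and $l$, in that order. We get $M\ge2(M-M_0)$, that is, $M\le2M_0$.

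Thus $f$ has norm at most $\sqrt2$ with respect to $M_0$. By the Riesz representation theorem in the completion, there is $z\in\mathcal W$ with $M_0(z)\le2$ and

$$|f(v)-M_0(v,z)|\le\tfrac\eta8M(v)^{1/2}\qquad(v\in\mathcal W).$$

Choose $F$ with $(M_0-M_F)(z)\le(\eta/8)^2$. The Cauchy–Schwarz inequality, applied to $M_F$ and to $M_0-M_F$, gives

$$|f(v)|\le(2M_F(v))^{1/2}+\tfrac\eta4M(v)^{1/2}.$$

If the lemma failed for some $K$, we could choose counterexamples $v_n$ with $\|v_n\|_2=1$ for $\mathcal U$-almost all $n$. In the limit, $|f(v)|\ge(2M_F(v))^{1/2}+\frac\eta2M(v)^{1/2}$. This is a contradiction, because $M(v)>0$ by (6). ∎

The next lemma is the heart of the paper.

**Lemma 8.** *Every pair has a blocking whose size is at most one fifth of its own.*

**Proof.** We may assume that $M(x)=|f|=1$. Put $\delta=10^{-5}$ and $\eta=\delta^2$, and take $a$ and $(F_n)$ from Lemma 7. Constants denoted by $C$ depend only on $H$.

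*Step 1: a subsequence.* The numbers

$$\rho_k=2^{-k}+\lim_{\mathcal U}\mathbb E\phi_k(x_n),\qquad \alpha_r=2^{-r}+\lim_{\mathcal U}\mathbb EN_{T_r}(x_n)\quad(r\text{ odd})$$

form summable sequences. Choose $p_0$ with $\lim_{\mathcal U}\mathbb EN_{>p_0}(x_n)<2$. By induction, pass to a subsequence supported in windows $I_i=(p_{i-1},p_i]$ such that, after relabelling:

- $\mathbb EN_{>p_0}(x_i)\le2$;
- $\mathbb E\phi_k(x_i)\le\rho_k$ and $\mathbb EN_{T_r}(x_i)\le\alpha_r$ for $k,r\le p_{i-1}$;
- the inequality of Lemma 7 holds for $f_i$ with $K=p_{i-1}$;
- the variables $\zeta_i=f_i(x_i)$ satisfy $|\mathbb E\zeta_i\bar\zeta_l|\le2^{-i}$ for $l<i$.

We may replace $F_i$ by $F_i\cap I_i$. By Lemma 4 and (A), for every $w$,

$$|f_i(w)|^2\le C_0H\,N_{I_i}(w). \tag{7}$$

*Step 2: the first averages.* For each large even $j$, take a weight $\mu$ from Lemma 6 and put

$$y_j=\sum\mu_i^{1/2}x_i,\qquad g_j=\sum\mu_i^{1/2}f_i .$$

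Let $J_j\subset(j,\infty)$ be the smallest interval containing the windows of $\mu$. Lemma 6 and (3) give

$$\|y_j\|^2\le H':=2C_0H,\qquad \mathbb EN_{>j}(y_j)\le4,\qquad \mathbb E\phi_j(y_j)\le800. \tag{8}$$

Treating $k<j$ by Lemma 6(c) and $k>j$ by Lemma 6(a), we also get, for odd $r<j$,

$$\mathbb EN_{T_r\setminus\{j\}}(y_j)\le\alpha_r':=2\alpha_r+C\sum_{k\in T_r}c_k. \tag{9}$$

The $\alpha'_r$ are summable. By (4) and Lemma 6(c), there is therefore a summable sequence $(\rho_k')$, independent of $j$, such that

$$\mathbb E\phi_k(y_j)\le\rho'_k\quad\text{for all }k<j,\text{ unless }k\text{ is odd and }j\in T_k. \tag{10}$$

Since $g_j(y_j)=\sum\mu_i\zeta_i$ and $\max\mu_i\le c_j$, we have $\|g_j(y_j)\|_2\to0$.

We claim that for large $j$ and every random vector $w$,

$$|\mathbb Eg_j(w)|\le(\mathbb E\phi_j(w))^{1/2}+\eta\,(\mathbb EN_{J_j}(w))^{1/2}. \tag{11}$$

For $j\ge a$, the set $F=\bigcup_{\mu_i>0}F_i$ lies in $\mathcal S_{a_j}$ by (S3) and (2). At each point of the probability space, choose $G\in\mathcal S_{b_j}$ minimizing $B_j(w;F,G)$. Let $w_i=I_iw$ where $G$ misses $I_i$, and $w_i=0$ elsewhere.

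If $G$ misses $I_i$ and $k\in I_i$, then $k^F\le k^{F_i}$ and $k^G>p_i$. Hence

$$2\sum_{\mu_i>0}N^{F_i}_{>p_{i-1}}(w_i)\le2B_j(w;F,G)\le\phi_j(w).$$

By Lemma 7 and Cauchy–Schwarz,

$$\Big|\mathbb E\sum\mu_i^{1/2}f_i(w_i)\Big|\le(\mathbb E\phi_j(w))^{1/2}+\tfrac\eta2(\mathbb EN_{J_j}(w))^{1/2}.$$

The windows that meet $G$ have total weight at most $c_j$. By (7), they contribute at most $(C_0Hc_jN_{J_j}(w))^{1/2}$ at each point. This proves (11) for large $j$.

*Step 3: the labels.* For large $j$ we shall find a label $(J_j,W_j)$ such that the function $\operatorname{dist}_j(w)=\inf_{z\in W_j}\phi_j(w-z)^{1/2}$ satisfies

$$\|\operatorname{dist}_j(y_j)\|_2\le4\delta,\qquad |\mathbb Eg_j(w)|\le\|\operatorname{dist}_j(w)\|_2+8\delta\big(\mathbb EN_{\{j\}\cup J_j}(w)\big)^{1/2} \tag{12}$$

for every random vector $w$.

By (A), we need only consider $w$ with values in $V=J_jc_{00}$. On $V$ the function $P=\phi_j^{1/2}$ is a norm, because $\beta^j_{a_j+m,b_j-m}(w)\ge\sum_{k\in J_j}|w(k)|^2$ for large $m$. So it is enough to find any subspace $W_j\subset V$ satisfying (12) with $3\delta$ and $7\delta$ in place of $4\delta$ and $8\delta$. A small perturbation then makes it rational. We assume that $\|g_j(y_j)\|_2\le\eta$.

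Suppose first that $y_j$ is non-random. If $P(y_j)\le\delta$, take $W_j=\{0\}$. Otherwise let $W_j$ be the span of $y_j$. Given $w$, choose a random scalar $\lambda$ with $P(w-\lambda y_j)=\operatorname{dist}_j(w)$. Then $|\lambda|\le2P(w)/\delta$. Applying (11) to $w-\lambda y_j$ and using (8), we get

$$|\mathbb Eg_j(w)|\le\|\operatorname{dist}_j(w)\|_2+\eta(\mathbb EN_{J_j}(w))^{1/2}+3\eta\|\lambda\|_2 ,$$

which is sufficient.

Suppose instead that $g_j$ is non-random. By (11) and the Hahn–Banach theorem, $g_j=g'+g''$ on $V$, where $|g'|\le P$ and $|g''|\le\eta N_{J_j}^{1/2}$. By (8), $\|g'(y_j)\|_2\le3\eta$. Let $\vartheta\le1$ be the norm of $g'$ with respect to $P$. If $\vartheta\le\delta$, take $W_j=V$. Otherwise take $W_j=\ker g'$, so that $\operatorname{dist}_j(w)=|g'(w)|/\vartheta$. In both cases the required inequalities follow.

*Step 4: the second averages.* Let $r\equiv1\pmod4$ be large, and define

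$$j_t=\sigma\big(r,(J_{j_1},W_{j_1}),\dots,(J_{j_{t-1}},W_{j_{t-1}})\big)\qquad(t\ge1).$$

Then $r+1<j_1<J_{j_1}<j_2<J_{j_2}<\cdots$, so these labels form a chain.

Take windows with end points $r+1,\max J_{j_1},\max J_{j_2},\dots$. By (8) and (10), Lemma 6 applies to $(y_{j_t})$, with $H'$ in place of $H$ and with $\rho'_r$ replaced by $H'$. Let $\mu$ be the weight it gives for the even integer $r+1$, and put

$$u=\sum_t\mu_t^{1/2}y_{j_t},\qquad g=\sum_t\mu_t^{1/2}g_{j_t}.$$

We first estimate $g$. Let $L_{j_t}=W_{j_t}$, and let $L_k=c_{00}$ for the other $k\in T_r$. This family is 0-admissible. Indeed, since $\sigma$ is injective, a chain can fail to satisfy $W_t\subset L_{k_t}$ only at the first place where it differs from ours. Thus $\phi_r(w)\ge\Theta\sum_t\operatorname{dist}_{j_t}(w)^2$. The sets $\{j_t\}\cup J_{j_t}$ are disjoint, so (12) and Cauchy–Schwarz give

$$|\mathbb Eg(w)|\le(\Theta^{-1/2}+8\delta)(\mathbb EN_{\ge r}(w))^{1/2}\le2\cdot10^{-4}\,(\mathbb EN_{\ge r}(w))^{1/2}. \tag{13}$$

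We now estimate $\mathbb E\phi_k(u)$, distinguishing three ranges of $k$.

*The range $k>r$.* By (8) and (10), $\mathbb EN_{>r+1}(y_{j_t})\le805$ for large $r$. So $\mathbb EN_{>r+1}(u)\le1610$. By (3), $\mathbb EN_{>r}(u)\le201\cdot1610<4\cdot10^5$.

*The range $k<r$.* For even $k$, Lemma 6(c) gives $\mathbb E\phi_k(u)\le Cc_k$. For odd $k$, the set $T_k$ contains neither $r+1$ nor any $j_t$. So (4), (9) and Lemma 6 give

$$\mathbb E\phi_k(u)\le\Theta\Big(2\alpha'_k+C\sum_{l\in T_k}c_l\Big).$$

These bounds are summable in $k$ and independent of $r$.

*The index $k=r$.* Fix a point of the probability space, a $\tau_r$-admissible family $L$ and an interval $E$. Call $t$ *bad* if $W_{j_t}\not\subset L_{j_t}$ or $E$ splits $J_{j_t}$. Since $\tau_r\le D_{r+1}$, the bad indices have total weight at most $3c_{r+1}$.

If $t$ is not bad, let $z\in W_{j_t}$ be a nearest point to $y_{j_t}$. Then $Ez\in L_{j_t}$. The term $k=j_t$ in the definition of $\gamma^r_{\tau_r}(u)$ is therefore at most

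$$\phi_{j_t}(u-\mu_t^{1/2}z)\le2\sum_{t'\ne t}\mu_{t'}\phi_{j_t}(y_{j_{t'}})+2\mu_t\operatorname{dist}_{j_t}(y_{j_t})^2 .$$

Every other term is at most $\phi_k(u)\le2\sum_t\mu_t\phi_k(y_{j_t})$. Adding, we obtain

$$\gamma^r_{\tau_r}(u)\le2\sum_t\mu_t\Big(N_{T_r\setminus\{j_t\}}(y_{j_t})+\operatorname{dist}_{j_t}(y_{j_t})^2\Big)+6c_{r+1}H'.$$

By (4), (9) and (12), for large $r$,

$$\mathbb E\phi_r(u)\le\Theta\big(2\alpha'_r+32\delta^2+6c_{r+1}H'+2C_0H'c_r\big)\le1.$$

Finally, let $r$ run through a sequence so sparse that the resulting $u$ and $g$ are supported in successive intervals. They are uniformly bounded, by Lemma 6(b) and (7). Moreover $g(u)=\sum\mu_tg_{j_t}(y_{j_t})\to0$ in $L_2$. So they form a blocking of $(x,f)$.

For this blocking, the three estimates give $M(u)\le10^6$, and (13) gives $|g|\le2\cdot10^{-4}$. Its size is at most $1/5$. ∎

**Proposition 4·1.** *Let $(x_n)\subset X$ and $(f_n)\subset X^*$ be weakly null. Let $(\xi_n)$ be uniformly bounded scalar random variables, not necessarily finitely valued, such that $f_n(x_n)\xi_n\to0$ weakly in $L_2$. Then*

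$$\inf_\lambda\Big\|\sum\lambda_nx_n\Big\|\,\Big\|\sum\lambda_n\xi_nf_n\Big\|_2=\inf_\lambda\Big\|\sum\lambda_n\xi_nx_n\Big\|_2\,\Big\|\sum\lambda_nf_n\Big\|=0,$$

*where $\lambda$ ranges over the finitely supported non-negative unit vectors of $\ell_2$.*

**Proof.** Pass to a subsequence. Approximate $x_n$ and $f_n$ to within $2^{-n}$ by vectors and functionals supported in common successive intervals. Approximate $\xi_n$ uniformly to within $2^{-n}$ by a finitely valued variable. Attaching $\xi_n$ to either side, we obtain a pair.

A blocking of a blocking is a blocking. So Lemma 8 and (6) give blockings with $\lim_{\mathcal U}\|u_l\|_2\|g_l\|_2$ as small as we wish. For each such blocking the two sequences are bounded, and the effect of the approximations tends to zero as $l\to\infty$. ∎

**Proof of Theorem 0·1(i).** We may assume that $(z_n)\subset X/Z$ is normalized. By reflexivity it is weakly null. Choose bounded sequences $x_n\in X$ and $f_n\in Z^\perp=(X/Z)^*$ with $Qx_n=z_n$ and $f_n(z_m)=\delta_{nm}$.

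Pass to a subsequence on which both converge weakly. The limit of $(x_n)$ lies in $Z$, and the limit of $(f_n)$ vanishes on every $z_m$. Subtracting these limits, we may assume that both sequences are weakly null.

For every $\lambda$ as in the proposition,

$$1=\mathbb E\Big(\sum\lambda_n\bar\xi_nf_n\Big)\Big(\sum\lambda_n\xi_nz_n\Big)=\Big(\sum\lambda_nf_n\Big)\Big(\sum\lambda_nz_n\Big).$$

The RUC inequality would therefore give $1\le C\|\sum\lambda_n\bar\xi_nf_n\|_2\|\sum\lambda_nx_n\|$. The RUD inequality would give $1\le C\|\sum\lambda_nf_n\|\|\sum\lambda_n\xi_nx_n\|_2$. Since an orthonormal sequence is weakly null, both contradict Proposition 4·1. ∎

## §5. Operators, and further properties.

**Proof of Theorem 0·1(ii).** Let $T:Y\to X/Z$ be bounded. For weakly null sequences $x=(x_n)$ in $Y$ and $f=(f_n)$ in $Z^\perp$, put

$$A(x,f)=\lim_{\mathcal U}f_n(Tx_n),\qquad A_0(x,f)=\lim_{\mathcal U}f_n(x_n).$$

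Suppose that $A_0(x,f)=0$ but $b=A(x,f)\ne0$. Pass to a subsequence such that

$$f_n(x_n)\to0,\qquad |f_n(Tx_n)-b|<|b|/4,\qquad \sum_{m\ne n}|f_m(Tx_n)|<|b|/4.$$

Then, for every non-negative finitely supported unit vector $\lambda$,

$$|b|/2\le\|T\|\,\Big\|\sum\lambda_nx_n\Big\|\,\Big\|\sum\lambda_nf_n\Big\|.$$

This contradicts Proposition 4·1 with $\xi_n=1$.

Thus, for each $x$, the functional $A(x,\cdot)$ is a multiple of $A_0(x,\cdot)$. A linear map for which every non-zero vector is an eigenvector is scalar, so $A=cA_0$ for some scalar $c$.

If $S=T-cQ|_Y$ were not compact, there would be a weakly null sequence $(x_n)$ in $Y$ with $\inf\|Sx_n\|>0$. Choose norming functionals $f_n\in Z^\perp$ for $Sx_n$, pass to a weakly convergent subsequence, and subtract its limit. We obtain $A(x,f)-cA_0(x,f)\ne0$, a contradiction. ∎

**Corollary.** *On every quotient of a closed subspace of $X$ or of $X^*$, every bounded operator is scalar plus compact. Every infinite-dimensional such space is H.I. and is not isomorphic to any proper subspace of itself.*

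**Proof.** Given $Z\subset Y$ and an operator on $Y/Z$, compose it with the quotient map $Y\to Y/Z$ and the inclusion $Y/Z\subset X/Z$, and apply (ii). The assertion for $X^*$ follows by duality. The class of spaces in question is closed under passing to closed subspaces. A projection of infinite rank and corank is not scalar plus compact, and neither is an isomorphism of an infinite-dimensional space onto a proper subspace. ∎

We end with the two limitations on (iii).

First, suppose that a space has a monotone basis, and that the two-dimensional subspaces of $[e_n:n\ge p]$ are $(1+\epsilon_p)$-isomorphic to Hilbert space, where $\epsilon_p\to0$. For successive $x,y$ in this tail, we have $\|x\|\le\|x+\lambda y\|$ for all $\lambda$. This makes $x$ and $y$ almost orthogonal for the Euclidean norm on their span. So $\|x+y\|^2$ is within a factor $1+\delta_p$ of $\|x\|^2+\|y\|^2$, where $\delta_p\to0$. A subsequence of the basis along which $\sum\delta_p<\infty$ then spans $\ell_2$. Thus a fixed $\epsilon>0$ is the best one can have.

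Second, the unconditional basic sequence problem has a positive answer for UMD spaces. These are reflexive, so the following observation suffices. It also shows that our weak Hilbert space has no infinite-dimensional UMD subspace.

**Proposition 5·1.** *In a UMD space, every normalized weakly null sequence has an unconditional subsequence.*

**Proof.** By Burkholder's characterization of UMD spaces (see [HNVW, Section 4.5]), there are a constant $\beta$ and a real function $U$ with

$$U(0,0)=0,\qquad U(u,v)\ge\|v\|^2-\beta^2\|u\|^2,$$

such that $z\mapsto U(u+z,v\pm z)$ is concave for all $u,v$ and both signs.

In the variables $u+v$ and $u-v$, the function $U$ is separately concave and bounded below on bounded sets. Hence it is bounded, and then Lipschitz, on bounded sets. The concave functions above are therefore weakly upper semicontinuous.

We may assume that the given sequence is basic, with coefficient functionals of norm at most $C$. By compactness, we can choose a subsequence $(z_n)$ such that

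$$U(u+az_n,v\pm az_n)\le U(u,v)+2^{-n}$$

whenever $|a|\le C$ and $u,v$ are combinations of $z_1,\dots,z_{n-1}$ with coefficients of modulus at most $C$. If $\|\sum a_nz_n\|=1$, it follows that $U(\sum a_nz_n,\sum\pm a_nz_n)\le1$. Hence $\|\sum\pm a_nz_n\|^2\le\beta^2+1$. ∎
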